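\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sT}{\mathsf T}
\newcommand{\sC}{\mathsf C}
\newcommand{\bk}{\mathbf k}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Heat semigroup and the generalized Anderson model]{Heat semigroup and the generalized parabolic Anderson model below dimension four}
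\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We renormalize the nonlinear equation $\partial_tu+Lu=F(u)\xi$, with $\xi$ a spatial white noise, for every conservative symmetric Markov semigroup $e^{-tL}$ on a finite measure space whose kernel is bounded by $Ct^{-\nu/2}$ for small $t$, with $\nu<4$. This is the whole subcritical range. We use no gradient estimate, continuity of the heat kernel, doubling property or locality of $L$. Spaces of infinite measure are covered for a weighted noise, under a mild tightness condition. The counterterms are local and involve no derivative of $u$, and a single one suffices for $\nu<3$. The approximations converge uniformly, for all times and all bounded initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{State of the art}

The generalized parabolic Anderson model
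\begin{equation}\tag{gPAM}
\partial_tu+Lu=F(u)\,\xi ,
\end{equation}
driven by a time-independent white noise, was solved for small times on the two-dimensional torus by Hairer \cite{H} and by Gubinelli, Imkeller and Perkowski \cite{GIP}. For a general operator $L$, its difficulty is measured by the exponent $\nu$ in the bound $p_t\lesssim t^{-\nu/2}$ on the heat kernel. The noise displaces the solution by $t^\delta$ in time $t$, where
$$
\delta:=1-\frac\nu4 .
$$
The equation needs a renormalization when $\nu\ge2$, and it is subcritical when $\nu<4$.

Bailleul and Bernicot \cite{BB} carried paracontrolled calculus to doubling spaces on which the heat kernel and its gradient have Gaussian bounds. Their calculus is of first order, which for white noise corresponds to $\nu<8/3$. On surfaces, with a weighted noise, they obtain local solutions of (gPAM) and global solutions of the linear equation. The geometric theories of \cite{BB2,DDD,HS} work on smooth manifolds.

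For rough spaces, the closest result is that of Yang \cite{Y}. He considers compact spaces with two-sided sub-Gaussian bounds, and solves (gPAM) locally in time when $\nu<8/3$ and the H\"older exponent of the heat kernel is large enough. For general bounded measurable coefficients on $\mathbb T^2$, his theorem covers the linear equation only. In flat space, global bounds for the nonlinear equation were proved for a range of regularities in \cite{CFW,SZZ}, and in the whole subcritical regime on the torus by Esquivel and Schwarzfischer \cite{ES}. The linear equation for the fractional Laplacian is treated in the whole subcritical regime in \cite{FMM}.

The existing ways of solving the nonlinear equation beyond $\nu=8/3$ use Taylor expansions in space, which have no counterpart on a fractal or for measurable coefficients. We show that they are not needed. A bound on the size of the heat kernel suffices, up to the critical dimension.

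\subsection{Correctors}

Write the regularized equation as $\partial_tu+Lu=N(x,u)$. We describe the nonlinearity $N$ through approximate solutions $\Phi(\cdot,a)$, one for each $a\in\R$, of the elliptic problem
$$
L\Phi+\lambda(\Phi-a)=N(\cdot,\Phi).
$$
We call $\Phi-a$ a corrector. The proof has three parts.

\begin{enumerate}
\item[\textbf{(1)}] \emph{The corrector determines the dynamics.} After the substitution $u=\Phi(x,v)$, the equation for $v$ contains $\Phi$ and its derivatives in $a$, but neither $N$ nor any space derivative of $\Phi$. Two nonlinearities whose correctors are uniformly close therefore have close dynamics.
\item[\textbf{(2)}] \emph{The corrector is small.} The function $\partial_a\Phi$ is a positive solution of the linearized problem. A ground state transform bounds the linearized resolvent, and hence the derivative of $\Phi$ with respect to the noise. The mean of $\Phi$ is controlled by varying $\lambda$, and this dictates the counterterms.
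\item[\textbf{(3)}] \emph{Consecutive regularizations are compared.} We compare the scales $\eps$ and $\eps/2$, with $\lambda$ a small power of $1/\eps$. The comparison gains a power of $\eps$, so all our estimates may lose $\eps^{-\eta}$ for small $\eta$. This allows us to replace $L$ by a bounded jump operator, for which no regularity theory is needed.
\end{enumerate}

Several ideas are borrowed. The substitution in (1) is in the line of the Doss--Sussmann transformation \cite{Do,Su} and of the exponential transform of \cite{HL}, used at the level of quadratic forms in \cite{MvZ,MO}. The family $\Phi(\cdot,a)$ is an approximate field of extremals; see \cite{CEF} for such fields in a non-local setting. Step (2) combines the use of the spectral gap inequality from \cite{LOTT} with Duch's separation of relevant and irrelevant terms along a flow \cite{Du}. Our norms are modelled on those of Koch and Tataru \cite{KT}, and we use test functions going back to Moser \cite{Mo} and to Alt and Luckhaus \cite{AL}. The passage from small to large times by comparison with constant initial data is the argument of \cite{ES}.

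\subsection{The generalized parabolic Anderson model in dimension less than four}

The setting is described in Section \ref{sec:setting}. Condition \eqref{U} is the bound $p_t\lesssim t^{-\nu/2}$ for $t\le1$. Condition \eqref{T} is a tightness condition, which always holds if the measure is finite. The basic regularization of the noise is $\xi^\eps=e^{-\eps L}\xi$.

Let $\mathcal K_n$ be the set of $n$-tuples of integers $\bk=(k_1,\dots,k_n)$ with $0\le k_1\le\dots\le k_n$ and $k_1+\dots+k_n=n-1$. Set $F_\bk:=F^{(k_1)}\cdots F^{(k_n)}$.

\begin{theorem}\label{thm:main}
Assume \eqref{U} with $2\le\nu<4$, and \eqref{T}. Let $\xi$ be a white noise with weight $\omega\in L^1\cap L^\infty$, and let $\xi^\eps$ be a regularization of $\xi$. There are deterministic bounded functions $c^\eps_\bk$ on $M$, with
$$
c^\eps_{(0,1)}=\E\big[\xi^\eps\,(1+L)^{-1}\xi^\eps\big],
$$
such that the following holds for every $F\in C^\infty_b(\R)$. Denote by $S^\eps_t$ the flow on $L^\infty$ of the equation
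\begin{equation}\label{eq:ren}
\partial_tu+Lu=N^\eps(\cdot,u):=F(u)\,\xi^\eps-\sum_{\substack{2\le n\le1/\delta\\ n\ \mathrm{even}}}\ \sum_{\bk\in\mathcal K_n}c^\eps_\bk\,F_\bk(u).
\end{equation}
There are an exponent $\varsigma>0$ and a random semiflow $(S_t)_{t\ge0}$ on $L^\infty$, which does not depend on the regularization, with these properties.
\begin{enumerate}
\item[(a)] \textbf{Convergence.} There are events $\Omega_\eps$ with $\mathbb P(\Omega_\eps^c)=O(\eps^p)$ for all $p$, and for all $T,R>0$ a finite random variable $C$, such that on $\Omega_\eps\cap\{C\eps\le1\}$
$$
\sup_{t\le T}\ \sup_{\|u_0\|_\infty\le R}\big\|S^\eps_tu_0-S_tu_0\big\|_\infty\le C\eps^\varsigma .
$$
In particular the convergence holds in probability, and almost surely along $\eps=2^{-j}$.
\item[(b)] \textbf{Global well-posedness.} Almost surely, the maps $S_t$ preserve order and are Lipschitz on bounded sets, locally uniformly in $t$. Moreover $\|S_tu_0\|_\infty\le\|u_0\|_\infty+C(1+t)$ for all $t$ and $u_0$, with $C$ a finite random variable.
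\item[(c)] \textbf{Small time behaviour.} Set $X_t:=\int_0^te^{-sL}\xi\,ds$. There is a finite random variable $C$ such that
$$
\sup_{a\in\R}\big\|S_ta-a-F(a)X_t\big\|_\infty\le Ct^{3\delta/2},\qquad 0<t\le1 .
$$
\end{enumerate}
\end{theorem}

The counterterms are given by \eqref{eq:counter}. For $\nu<3$ only the index $(0,1)$ occurs, and \eqref{eq:ren} reads
$$
\partial_tu+Lu=F(u)\,\xi^\eps-c^\eps_{(0,1)}\,F'(u)F(u).
$$
Fourth order terms enter at $\nu=3$, as they do for the linear equation in $\R^3$ \cite{HL2}. When $\omega=1$ and $p_t(x,x)\simeq t^{-\nu/2}$, the standard deviation of $X_t(x)$ is of order $t^\delta$. Part (c) thus shows that the renormalization does not suppress the noise.

The range of $\nu$ cannot be enlarged. On $\mathbb T^4$ with $F\equiv1$, every $F_\bk$ with $n\ge2$ vanishes, and $S^\eps_t0$ is a Gaussian field whose pointwise variance diverges as $\eps\to0$.

In two respects we do not recover \cite{BB}. We take $F$ smooth rather than $C^3_b$; the proof uses finitely many derivatives, and we have not optimized their number. Also, the solution is constructed as the limit of the renormalized equations, and not as a fixed point in a space of paracontrolled distributions. The linear equation is covered by Remark \ref{rem:linear}.

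Section \ref{sec:semigroup} introduces the setting and the jump approximation of $L$. The linear estimates are proved in Section \ref{sec:linear}. Section \ref{sec:correctors} contains the deterministic theory of correctors. The stochastic estimates and Theorem \ref{thm:main} are proved in Section \ref{sec:pam}. Two lemmas on the heat kernel are proved in the Appendix.

\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$, $\|\cdot\|_{p\to q}$ for operator norms, and $\langle f,g\rangle=\int fg\,d\mu$. The norm $\|\cdot\|_\infty$ is taken over all variables, time included.
\item Functions $\phi(x,a)$ on $M\times\R$ are smooth in $a$, and $\|\phi\|_{\sC^m}:=\max_{j\le m}\|\partial_a^j\phi\|_\infty$. Nonlinearities have all these norms finite. For a function $v$ on $M$, we write $\phi(v)$ for $x\mapsto\phi(x,v(x))$.
\item Constants in $\lesssim$ never depend on the scale parameters $\eps,\lambda,\Lambda,\tau$.
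\end{itemize}

\section{The heat semigroup and its jump approximation}\label{sec:semigroup}

\subsection{Setting and examples}\label{sec:setting}

Let $(M,\mu)$ be a $\sigma$-finite standard measure space, and $L$ a non-negative self-adjoint operator on $L^2(\mu)$. We assume that $P_t=e^{-tL}$ has a symmetric measurable kernel $p_t\ge0$, which satisfies the Chapman--Kolmogorov equation and $\int p_t(x,y)\mu(dy)=1$. We assume that, for some $c_0\ge1$ and $2\le\nu<4$,
\begin{equation}\tag{U}\label{U}
p_t(x,y)\le c_0\,t^{-\nu/2}\qquad(0<t\le1),
\end{equation}
and that for every $x\in M$ there is a function $\rho_x\ge1$ with
\begin{equation}\tag{T}\label{T}
\int\rho_x^{-c_0}d\mu\le c_0,\qquad(P_t\rho_x)(x)\le c_0e^{c_0t}\quad(t>0).
\end{equation}
If \eqref{U} holds with an exponent smaller than $2$, it holds with $\nu=2$. Here are some examples.

\begin{enumerate}
\item \textbf{Finite measure.} Take $\rho_x=1$, so that \eqref{U} is the only condition. This covers the generalized Sierpinski carpets of spectral dimension less than four \cite{BaBa}. It also covers the product of two Sierpinski gaskets, for which $\nu\approx2.73$.
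\item \textbf{Doubling spaces.} Assume the Gaussian upper bound of \cite{BB}, that $\mu(B(x,r))\gtrsim r^\nu$ for $r\le1$, and that unit balls have bounded measure. Take $\rho_x=1+d(x,\cdot)$. No bound on the gradient of $p_t$ is required.
\item \textbf{Measurable coefficients.} By \cite{Ar}, one can take $L=-\dv(A\nabla)$ on $\mathbb T^d$ or $\R^d$, for $d\le3$ and any bounded, measurable, symmetric and uniformly elliptic $A$.
\item \textbf{Non-local operators.} For $L=(-\Delta)^{\alpha/2}$ on $\R^d$, with $d/2<\alpha<2$, take $\nu=\max(2,2d/\alpha)$ and $\rho_x=(1+|x-\cdot|)^{\alpha/2}$.
\end{enumerate}

For $\lambda\ge1$ set $G_\lambda:=\int_0^\infty e^{-\lambda t}P_t\,dt$. On $L^\infty$, the operator $L$ is defined by $LG_\lambda=I-\lambda G_\lambda$. Since $\|P_t\|_{2\to\infty}\lesssim(t\wedge1)^{-\nu/4}$, we have
\begin{equation}\label{eq:G}
\|G_\lambda\|_{\infty\to\infty}\le\lambda^{-1},\qquad\|G_\lambda\|_{2\to\infty}\lesssim\lambda^{-\delta}.
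\end{equation}
Set $\vartheta_0:=c_0/(1+c_0)$. H\"older's inequality and \eqref{T} give, for $g\ge0$,
\begin{equation}\label{eq:tight}
\int g^\vartheta d\mu\le c_0\langle g,\rho_x\rangle^\vartheta\qquad(\vartheta_0\le\vartheta\le1).
\end{equation}

Evolution equations are understood in mild form, in the class of bounded functions. If $\|N\|_{\sC^1}<\infty$, the equation $\partial_tu+Lu=N(u)+f$ has a unique global solution for bounded data. This solution is monotone in the data, as one sees from Picard iteration after adding $\|N\|_{\sC^1}u$ to both sides.

The white noise with weight $0\le\omega\in L^1\cap L^\infty$ is $\xi=\sqrt\omega\,\mathbb W$, where $\mathbb W$ is an isonormal Gaussian process on $L^2(\mu)$. A \emph{regularization} is a family $\xi^\eps=K_\eps^2\xi$, $0<\eps\le1$, where $K_\eps$ is a symmetric Markov operator with
\begin{equation}\label{eq:moll}
K_\eps(x,y)\lesssim\eps^{-\nu/2},\qquad\|f-K_\eps f\|_2\lesssim\eps^{1/2}\|L^{1/2}f\|_2 .
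\end{equation}
One can always take $K_\eps=P_{\eps/2}$. In Example (3), convolution with an even mollifier of width $\sqrt\eps$ is also allowed.

\subsection{Jump approximation}

For $0<\tau\le1$ set
$$
\ell:=\frac{I-P_\tau}\tau,\qquad Q_t:=e^{-t\ell},\qquad G^\tau_\lambda:=(\ell+\lambda)^{-1},\qquad J:=\frac{p_\tau}\tau .
$$
A \emph{vector field} is an antisymmetric function $A$ on $M\times M$. We write
$$
\nabla f(x,y):=f(x)-f(y),\qquad\overline f(x,y):=\tfrac12\big(f(x)+f(y)\big),
$$
$$
\dv A(x):=\int A(x,y)J(x,y)\mu(dy),\qquad|A|^2(x):=\int A(x,y)^2J(x,y)\mu(dy).
$$
Then $\ell=\dv\nabla$ and $\langle\dv A,f\rangle=\frac12\iint A\,\nabla f\,J$. We set $\cE(f):=\frac12\iint(\nabla f)^2J$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:approx}
There is $c\in(0,1)$ such that $\int_0^\infty e^{-t}\|P_t-Q_t\|_{\infty\to\infty}\,dt\lesssim\tau^c$. In particular $\|G_\lambda-G_\lambda^\tau\|_{\infty\to\infty}\lesssim\tau^c$ for $\lambda\ge1$.
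\end{lemma}

The letter $c$ keeps this meaning below. The second lemma is our substitute for gradient estimates.

\begin{lemma}\label{lem:weights}
Let $\eta>0$, $x\in M$ and $\tau\le s\le1$, and set $g_r:=Q_r\,p_\tau(x,\cdot)$. There are a function $\chi$ on $M$ and functions $\zeta_r$ on $M\times M$ such that, for $s\le r\le2s$,
$$
g_r+s|\partial_rg_r|\le\chi^2,\qquad|\nabla g_r|\le\big(\overline{\chi^2}\big)^{1/2}\zeta_r,\qquad\|\chi\|_2^2+s\,\cE(\chi)+s\iint\zeta_r^2J\le C_\eta\tau^{-\eta}.
$$
The constant does not depend on $x,s,\tau$.
\end{lemma}

\section{Schauder estimates without gradient bounds}\label{sec:linear}

In this section $1\le\lambda\le1/\tau$, and functions may depend on a time $t\ge0$.

\subsection{Norms}

Call a pair $(I,\chi)$ \emph{admissible} if $I\subset\R_+$ is an interval with $|I|\le1/\lambda$, and $\chi\in L^2(\mu)$ satisfies $\|\chi\|_2^2+|I|\,\cE(\chi)\le1$. For a function $k$ and a vector field $A$, set
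$$
[k]:=\tau\|k\|_\infty+\sup_{(I,\chi)\ \mathrm{admissible}}\int_I\langle|k(t)|,\chi^2\rangle\,dt,\qquad[A]_2:=\|A\|_\infty+\big[|A|^2\big]^{1/2}.
$$
With $\Delta_hf:=f(\cdot+h)-f$ the time increment, set
$$
\|f\|_\sT:=\|f\|_\infty+\big[\tau(\partial_tf)^2\big]^{1/2}+\sup_{0<h\le1/\lambda}\big[h^{-1}(\Delta_hf)^2\big]^{1/2},\qquad\|f\|_\sA:=\|f\|_\sT+[\nabla f]_2 .
$$
For fixed $\tau$, these two norms are equivalent to $\|f\|_\infty+\|\partial_tf\|_\infty$. We denote by $\sA$ the corresponding Banach space. Forward time shifts do not increase $[\,\cdot\,]$, and the definitions give
\begin{equation}\label{eq:rules}
\begin{gathered}
[1]\le2/\lambda,\qquad[gk]\le\|g\|_\infty[k],\qquad[gk]^2\le[g^2][k^2],\qquad[k]\le\tau\|k\|_\infty+\int_0^\infty\|k(t)\|_\infty dt,\\
\|fg\|_\sT\le\|f\|_\sT\|g\|_\sT,\qquad\|\phi(f)\|_\sT\le\|\phi(f)\|_\infty+\|\partial_a\phi\|_\infty\|f\|_\sT .
\end{gathered}
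\end{equation}
If $k$ does not depend on time, then
\begin{equation}\label{eq:kato}
[k]\le\tau\|k\|_\infty+\big\|G_\lambda^\tau|k|\big\|_\infty .
\end{equation}
Indeed, let $u=G^\tau_\lambda|k|+\sigma$ with $\sigma>0$. Since $\nabla u\,\nabla(\chi^2/u)\le(\nabla\chi)^2$, we have
$$
\langle|k|,\chi^2\rangle\le\|u\|_\infty\big\langle(\ell+\lambda)u,\chi^2/u\big\rangle\le\|u\|_\infty\big(\cE(\chi)+\lambda\|\chi\|_2^2\big),
$$
and we let $\sigma\to0$.

\begin{lemma}\label{lem:young}
For every admissible pair,
$$
\Big|\int_I\langle f\,\partial_t\beta,\chi^2\rangle\,dt\Big|\lesssim\log(2/\tau)\,\|f\|_\sT\|\beta\|_\sT .
$$
\end{lemma}

\begin{proof}
Assume $\|f\|_\sT=\|\beta\|_\sT=1$. Let $h_j=2^{-j}/\lambda$, and choose $m$ with $\tau/2<h_m\le\tau$. Set $f_j(t)=h_j^{-1}\int_t^{t+h_j}f$ for $0\le j\le m$, and $f_{m+1}=f$. Define $\beta_j$ in the same way. For $j\le m$ we have
$$
\big[(f_{j+1}-f_j)^2\big]\lesssim h_j,\qquad\big[(\partial_tf_j)^2\big]+\big[(\partial_tf_{j+1})^2\big]\lesssim h_j^{-1},
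$$
and likewise for $\beta$. The difference $f_{j+1}\partial_t\beta_{j+1}-f_j\partial_t\beta_j$ equals
$$
(f_{j+1}-f_j)\,\partial_t\beta_{j+1}-(\beta_{j+1}-\beta_j)\,\partial_tf_j+\partial_t\big(f_j(\beta_{j+1}-\beta_j)\big).
$$
Each of the three terms contributes $O(1)$ to the integral. So does $f_0\partial_t\beta_0$, which is bounded by $2\lambda$. It remains to sum over $j\le m\lesssim\log(2/\tau)$.
\end{proof}

\subsection{The parabolic estimate}

\begin{proposition}\label{prop:schauder}
Let $f$ solve $(\partial_t+\ell+\lambda)f=\dv A+k+\partial_t\beta$. For every $\eta>0$,
$$
\|f\|_\sA\le C_\eta\tau^{-\eta}\big(\|f(0)\|_\infty+[A]_2+[k]+\|\beta\|_\sT\big).
$$
If $A$ and $k$ do not depend on time, then $\|G^\tau_\lambda(\dv A+k)\|_\sA\le C_\eta\tau^{-\eta}([A]_2+[k])$.
\end{proposition}

\begin{proof}
Write $\mathfrak s$ for the right hand side of the equation, and set
$$
\Sigma:=[A]_2+[k]+\|\beta\|_\sT,\qquad\alpha_0:=\|f\|_\infty,\qquad\alpha_1:=[\nabla f]_2,\qquad\alpha_2:=\|f\|_\sT .
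$$
We may assume that $\Sigma$ and $\|f(0)\|_\infty$ are finite. Then $\tau\|\mathfrak s\|_\infty\lesssim\Sigma$, and the $\alpha_i$ are finite because $\ell$ is bounded.

\step{Step 1 -- the uniform bound.} The equation reads $\partial_tf+(\tau^{-1}+\lambda)f=\tau^{-1}P_\tau f+\mathfrak s$. Hence
$$
\alpha_0\le\|f(0)\|_\infty+\|P_\tau f\|_\infty+\tau\|\mathfrak s\|_\infty .
$$
With $g_r$ as in Lemma \ref{lem:weights},
$$
P_\tau f(t,x)=e^{-\lambda t}\langle g_t,f(0)\rangle+\int_0^te^{-\lambda r}\langle g_r,\mathfrak s(t-r)\rangle\,dr .
$$
The range $r\le\tau$ contributes at most $\tau\|\mathfrak s\|_\infty$. Consider a range $[s,s']\subset[s,2s]$ with $\tau\le s\le1/\lambda$, and use Lemma \ref{lem:weights}. The term $k$ contributes at most $\int_s^{s'}\langle|k(t-r)|,\chi^2\rangle dr\lesssim\tau^{-\eta}[k]$. The term $\dv A$ contributes at most
$$
\Big(\int_s^{s'}\big\langle|A|^2(t-r),\chi^2\big\rangle\,dr\Big)^{1/2}\Big(\int_s^{s'}\iint\zeta_r^2J\,dr\Big)^{1/2}\lesssim\tau^{-\eta}[A]_2 .
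$$
In the term $\partial_t\beta$ we integrate by parts in $r$. Since $s\|\partial_rg_r\|_1\lesssim\tau^{-\eta}$ and $s\lambda\le1$, it contributes $O(\tau^{-\eta}\|\beta\|_\infty)$.

We need $O(\log(2/\tau))$ such ranges to cover $[\tau,1/\lambda]$. The range $[n/\lambda,(n+1)/\lambda]$, $n\ge1$, reduces to $[1/\lambda,2/\lambda]$ after factoring out $e^{-(n-1)}Q_{(n-1)/\lambda}$. As $\eta$ is arbitrary, we obtain
\begin{equation}\label{eq:sup}
\alpha_0\lesssim\|f(0)\|_\infty+\tau^{-\eta}\Sigma .
\end{equation}

\step{Step 2 -- space increments.} Let $(I,\chi)$ be admissible. We have
$$
\nabla(\chi^2g)=\overline{\chi^2}\,\nabla g+\overline g\,\nabla(\chi^2),\qquad|\nabla(\chi^2)|\le2\big(\overline{\chi^2}\big)^{1/2}|\nabla\chi| .
$$
By the Cauchy--Schwarz inequality, for any vector field $B$ and any function $g$,
\begin{equation}\label{eq:pair}
\int_I\big|\langle\dv B,\chi^2g\rangle\big|\,dt\lesssim[B]_2\big([\nabla g]_2+\|g\|_\infty\big).
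\end{equation}
In the same way,
$$
\int_I\langle\ell f,\chi^2f\rangle\,dt\ge\frac12\int_I\big\langle|\nabla f|^2,\chi^2\big\rangle\,dt-2\alpha_0\alpha_1 .
$$
Multiply the equation by $\chi^2f$, integrate over $I\times M$, and use Lemma \ref{lem:young} for the term $\partial_t\beta$. Taking the supremum over $(I,\chi)$ gives
\begin{equation}\label{eq:space}
\alpha_1^2\lesssim\alpha_0^2+\alpha_0\alpha_1+\Sigma(\alpha_0+\alpha_1)+\log(2/\tau)\,\Sigma\,\alpha_2 .
\end{equation}

\step{Step 3 -- time increments.} Since $\tau(\dv B)^2\le|B|^2$, the equation gives
$$
\tau(\partial_tf)^2\lesssim|A-\nabla f|^2+\tau k^2+\tau(\partial_t\beta)^2+\tau\lambda^2f^2 .
$$
Hence $[\tau(\partial_tf)^2]\lesssim(\alpha_0+\alpha_1+\Sigma)^2$. The same bound holds for $\tau\|h^{-1}(\Delta_hf)^2\|_\infty$, which is at most $2\alpha_0\tau\|\partial_tf\|_\infty$. Next,
$$
\Delta_hf=\Delta_h\beta+\int_0^h\big(\dv(A-\nabla f)+k-\lambda f\big)(\cdot+r)\,dr .
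$$
Multiply by $h^{-1}\chi^2\Delta_hf$, integrate over $I\times M$, and apply \eqref{eq:pair} with $g=\Delta_hf$. We get
$$
\alpha_2^2\lesssim\alpha_2\Sigma+(\alpha_0+\alpha_1+\Sigma)^2,
$$
so $\alpha_2\lesssim\alpha_0+\alpha_1+\Sigma$. With \eqref{eq:space} this gives $\alpha_1+\alpha_2\lesssim\alpha_0+\log(2/\tau)\Sigma$, and \eqref{eq:sup} proves the first claim.

For the second claim, let $f=G_\lambda^\tau(\dv A+k)$. The solution started from $0$ converges uniformly to $f$ as $t\to\infty$, so \eqref{eq:sup} bounds $\|f\|_\infty$. We then apply the first claim to the stationary solution $f$.
\end{proof}

\subsection{Ground state transform}

Let $V=\sum_{n\ge1}\theta^nV_n$ be a formal power series with coefficients in $L^\infty(\mu)$. We regard $H=L+\lambda-V$ as a formal perturbation of $L+\lambda$, and set
\begin{equation}\label{eq:H}
H^{-1}:=\sum_{j\ge0}(G_\lambda V)^jG_\lambda=\sum_{n\ge0}\theta^nW_n,\qquad\psi:=\lambda H^{-1}1=1+\sum_{n\ge1}\theta^n\psi_n .
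\end{equation}
Up to a negligible error, the operators $W_n$ are controlled by the $\psi_i$ alone.

\begin{proposition}\label{prop:ground}
For every $n\ge0$ there is an operator-valued polynomial $\mathcal W_n(\psi_1,\dots,\psi_n)$, which depends on $\lambda$ and $\tau$, with the following properties.
\begin{enumerate}
\item[(i)] It is a sum of $O(1)$ terms $\mathcal W(\psi_{i_1},\dots,\psi_{i_m})$ with $i_1+\dots+i_m=n$, where $\mathcal W$ is multilinear and, for every $\eta>0$,
$$
\big\|\mathcal W(g_1,\dots,g_m)k\big\|_\infty\le C_\eta\tau^{-\eta}\,[k]\prod_i\|g_i\|_\infty .
$$
\item[(ii)] We have $\|W_n-\mathcal W_n(\psi_1,\dots,\psi_n)\|_{\infty\to\infty}\lesssim\tau^{c/2}\big(1+\max_{i\le n}\|V_i\|_\infty\big)^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $H_\tau$, $W_n^\tau$ and $\psi^\tau$ with $\ell$ in place of $L$. Since $H_\tau\psi^\tau=\lambda$, we have
$$
H_\tau(\psi^\tau f)(x)=\lambda f(x)+\int\psi^\tau(y)\,\nabla f(x,y)\,J(x,y)\mu(dy).
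$$
Multiplying by $\psi^\tau(x)$ gives $\psi^\tau H_\tau\psi^\tau=\ell+\lambda+\mathcal B$, where
$$
\mathcal Bf:=\dv\big((\psi^\tau\otimes\psi^\tau-1)\nabla f\big)+\lambda(\psi^\tau-1)f .
$$
Therefore
$$
H_\tau^{-1}k=\psi^\tau\sum_{j\ge0}(-G_\lambda^\tau\mathcal B)^jG_\lambda^\tau(\psi^\tau k).
$$
The coefficient of $\theta^n$ defines $\mathcal W_n$, so that $W_n^\tau=\mathcal W_n(\psi_1^\tau,\dots,\psi^\tau_n)$. For a bounded symmetric function $b(x,y)$ and a bounded function $g$, Proposition \ref{prop:schauder} gives
$$
\big\|G^\tau_\lambda\big(\dv(b\nabla f)+\lambda gf\big)\big\|_\sA\lesssim\tau^{-\eta}\big(\|b\|_\infty+\|g\|_\infty\big)\|f\|_\sA .
$$
It also gives $\|G_\lambda^\tau(gk)\|_\sA\lesssim\tau^{-\eta}\|g\|_\infty[k]$. This proves (i), after symmetrizing the tensor products.

Let $B=1+\max_{i\le n}\|V_i\|_\infty$. Since $\lambda G_\lambda1=\lambda G^\tau_\lambda1=1$, Lemma \ref{lem:approx} gives $\|\psi_i-\psi_i^\tau\|_\infty\lesssim\tau^cB^i$. It also gives $\|W_n-W_n^\tau\|_{\infty\to\infty}\lesssim\tau^cB^n$. As $\|\psi_i\|_\infty+\|\psi_i^\tau\|_\infty\lesssim B^i$, part (ii) follows from (i).
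\end{proof}

\section{Calculus with correctors}\label{sec:correctors}

This section is deterministic. An exponent $B\ge1$ is fixed, and $\Lambda\ge1$ is a large parameter. We set
$$
\kappa:=\Lambda^{-9\delta/10},\qquad\Theta:=\Lambda^{\delta/20}.
$$

\begin{definition}\label{def:corrector}
Let $\|N\|_{\sC^4}\le\Lambda^B$. A function $\phi(\cdot,a)=G_\Lambda y(\cdot,a)$ is a \emph{corrector of scale $\Lambda$} for $N$ if
$$
\|\phi\|_{\sC^4}\le\kappa,\qquad\big\|y-N(\cdot,a+\phi)\big\|_{\sC^4}\le\Lambda^{-3}.
$$
Two nonlinearities $N,\bar N$ are \emph{$\Lambda$-close} if they have correctors of scale $\Lambda$ with $\|\phi-\bar\phi\|_{\sC^4}\le\Lambda^{-3}$.
\end{definition}

These notions are invariant under translations of the variable $a$. Note that $N-\bar N$ may be as large as $\Lambda^B$.

\subsection{The damped equation}

Let $\cD_N(u_0,w)$ be the solution of
$$
(\partial_t+L+\Lambda)u=N(u)+\Lambda w,\qquad u(0)=u_0 .
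$$
Set $\cR k(t):=\int_0^te^{-\Lambda r}P_rk(t-r)\,dr$, and define $\cR^\tau$ with $Q_r$ in place of $P_r$. Pairs of bounded functions carry the sum of the two uniform norms.

\begin{proposition}\label{prop:damped}
For every $R\ge1$ there is $\Lambda_0(R)$ such that the following holds for $\Lambda\ge\Lambda_0(R)$, on the set $\{\|u_0\|_\infty\le R,\ \|w\|_\infty\le R\}$.
\begin{enumerate}
\item[(i)] If $N$ and $\bar N$ are $\Lambda$-close, then the map $\cD_N-\cD_{\bar N}$, with values in $L^\infty(\R_+\times M)$, is bounded by $\Lambda^{-2}$ and is $\Lambda^{-2}$-Lipschitz.
\item[(ii)] If $G_\Lambda y$ is a corrector of scale $\Lambda$ for $N$, then
$$
\big\|\cD_N(0,w)-\cR\big(\Lambda w+y(\cdot,0)\big)\big\|_\infty\lesssim\Theta^3\kappa\,\big(\|w\|_\infty+\kappa\big).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
We use the norms of Section \ref{sec:linear} with $\lambda=\Lambda$, and take for $\tau$ a fixed negative power of $\Lambda$ with $\tau^{c/2}\Lambda^B\le\Lambda^{-4}$. For large $\Lambda$, and a suitable $\eta$, the constant $C_\eta\tau^{-\eta}$ in Proposition \ref{prop:schauder} is at most $\Theta/(3R)$.

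Since $\|y\|_{\sC^4}\lesssim\Lambda^B$, Lemma \ref{lem:approx} lets us replace $\phi$ by $G_\Lambda^\tau y$, which we still call $\phi$. With $\Phi:=a+\phi$, we then have
\begin{equation}\label{eq:residual}
\ell\Phi(\cdot,a)+\Lambda\phi(\cdot,a)=N(\cdot,\Phi(\cdot,a))+r(\cdot,a),\qquad\|r\|_{\sC^3}\lesssim\Lambda^{-3}.
\end{equation}
The bounds on $\phi$ and $\phi-\bar\phi$ persist up to constants. Set $\psi:=\partial_a\Phi$, which is close to $1$.

\step{Step 1 -- change of unknown.} Let $v\in\sA$ and $\tilde u=\Phi(v)$. Using \eqref{eq:residual} with $a=v(x)$, we find that $(\partial_t+\ell+\Lambda)\tilde u-N(\tilde u)$ equals, at the point $x$,
\begin{equation}\label{eq:conj}
\psi(v)\,\partial_tv+\int\big\{\Phi(x',v(x))-\Phi(x',v(x'))\big\}J(x,x')\mu(dx')+\Lambda v+r(v).
\end{equation}
For $a,a'\in\R$ write $a_\sigma=a'+\sigma(a-a')$, and define
\begin{gather*}
b(x,x',a,a'):=\int_0^1\psi(x,a_\sigma)\psi(x',a_\sigma)\,d\sigma-1,\qquad\beta(x,a):=\int_0^a\big(\psi(x,s)^2-1\big)\,ds,\\
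q(x,x',a,a'):=\int_0^1\Big(\int_\sigma^1\partial_a\psi(x,a_{\sigma'})\,d\sigma'\Big)\psi(x',a_\sigma)\,d\sigma .
\end{gather*}
Then
$$
\psi(x,a)\big\{\Phi(x',a)-\Phi(x',a')\big\}=(1+b)(a-a')+q\,(a-a')^2 .
$$
Write $b(v)$ and $q(v)$ for the values at $(a,a')=(v(x),v(x'))$. The function $b(v)$ is symmetric in $(x,x')$, so $b(v)\nabla v$ is a vector field. Multiplying \eqref{eq:conj} by $\psi(v)$, we see that
$$
(\partial_t+\ell+\Lambda)\tilde u=N(\tilde u)+\Lambda w+e,\qquad\tilde u(0)=u_0,
$$
is equivalent to
\begin{equation}\label{eq:v}
\begin{aligned}
(\partial_t+\ell+\Lambda)v={}&\Lambda w-\partial_t\beta(v)-\dv\big(b(v)\nabla v\big)-\int q(v)(\nabla v)^2J\,d\mu\\
&+\Lambda\big(\psi(v)-1\big)(w-v)+\psi(v)\big(e-r(v)\big),\\
v(0)={}&u_0-\phi(v(0)).
\end{aligned}
\end{equation}
The functions $\phi$, $\psi-1$, $\partial_a\beta$, $b$, $q$ and their first two derivatives in $a,a'$ are $O(\kappa)$. They change by $O(\Lambda^{-3})$ when $\phi$ is replaced by $\bar\phi$.

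\step{Step 2 -- from $\ell$ back to $L$.} Set $d_0:=e^{-\Lambda t}(P_t-Q_t)u_0$. We couple \eqref{eq:v} with a second unknown $d\in L^\infty(\R_+\times M)$, through the relations
\begin{equation}\label{eq:d}
\begin{gathered}
u:=\Phi(v)+d_0+\tau^{c/2}d,\qquad e:=N(u)-N(\Phi(v)),\\
d=\tau^{-c/2}(\cR-\cR^\tau)\big(N(u)+\Lambda w\big).
\end{gathered}
\end{equation}
If $(v,d)$ solves \eqref{eq:v} and \eqref{eq:d}, then $\Phi(v)=e^{-\Lambda t}Q_tu_0+\cR^\tau(N(u)+\Lambda w)$ by Step 1. Adding $d_0+\tau^{c/2}d$ shows that $u=\cD_N(u_0,w)$.

\step{Step 3 -- fixed point.} Write $z=(v,d)\in\sA\times L^\infty$ and $p=(u_0,w)$. The system has the form
$$
z=z_0(p)+\cT(z,p),\qquad z_0(p):=\big(e^{-\Lambda t}Q_tu_0+\Lambda\cR^\tau w,\ 0\big).
$$
The linear map $z_0$ has norm at most $\Theta$, and $\|z_0(p)\|\le\Theta$ on our set of parameters. The map $\cT$ is made of bounded multilinear maps and superposition operators, so it is smooth. We estimate it, with its first two derivatives in $(z,p)$, on the ball $\|z\|\le2\Theta$.

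By \eqref{eq:rules}, the term $\beta(v)$ is $O(\kappa\Theta)$ in $\|\cdot\|_\sT$, and $b(v)\nabla v$ is $O(\kappa\Theta)$ in $[\,\cdot\,]_2$. The quadratic term and the term $\Lambda(\psi(v)-1)(w-v)$ are $O(\kappa\Theta^2)$ in $[\,\cdot\,]$. The term $\phi(v(0))$ is $O(\kappa)$ in $L^\infty$. These bounds hold with $\Lambda^{-3}$ in place of $\kappa$ for the differences of the terms associated with $\phi$ and $\bar\phi$.

The remaining terms are negligible. Lemma \ref{lem:approx} and \eqref{eq:rules} give
$$
\big[d_0+\tau^{c/2}d\big]\lesssim\tau^{c/2}\big(\|u_0\|_\infty+\|d\|_\infty\big),
$$
and we have
$$
e=(d_0+\tau^{c/2}d)\int_0^1\partial_aN\big(\Phi(v)+\sigma(d_0+\tau^{c/2}d)\big)\,d\sigma .
$$
So $\psi(v)(e-r(v))$ is $O(\Theta\Lambda^{-4})$ in $[\,\cdot\,]$. By Lemma \ref{lem:approx}, the right hand side of the equation for $d$ is $O(\Lambda^{-4})$. The same bounds hold for the first two derivatives of these terms.

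Proposition \ref{prop:schauder} now gives
$$
\|\cT\|_{C^2}\lesssim\Theta^3\kappa=\Lambda^{-3\delta/4},\qquad\|\cT-\bar\cT\|_{C^1}\lesssim\Theta^3\Lambda^{-3},
$$
where $\bar\cT$ is the map associated with $\bar N$. For large $\Lambda$, both systems have a unique solution in the ball, and $\|z-\bar z\|\lesssim\Theta^3\Lambda^{-3}$. The identity $\partial_pz=(I-\partial_z\cT)^{-1}(z_0+\partial_p\cT)$ gives
$$
\|\partial_pz\|\lesssim\Theta,\qquad\|\partial_pz-\partial_p\bar z\|\lesssim\Theta^4\Lambda^{-3}.
$$
The term $d_0$ is the same for $N$ and $\bar N$, so
$$
u-\bar u=\Phi(v)-\bar\Phi(\bar v)+\tau^{c/2}(d-\bar d).
$$
This function of $p$ has $C^1$ norm $O(\Theta^4\Lambda^{-3})$, which proves (i).

\step{Step 4 -- proof of (ii).} Here $u_0=0$ and $d_0=0$. Set $v^\circ:=\Lambda\cR^\tau w-e^{-\Lambda t}Q_t\phi(\cdot,0)$, so that $\|v^\circ\|_\sA\lesssim\Theta(\|w\|_\infty+\kappa)$. Proposition \ref{prop:schauder} applied to $v-v^\circ$ gives
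$$
\|v-v^\circ\|_\sA\lesssim\kappa\Theta^2\|v\|_\sA+\kappa\Theta\|w\|_\infty+\Theta^2\Lambda^{-4}.
$$
Since $\kappa\Theta^2$ is small, we deduce that
$$
\|v\|_\sA\lesssim\Theta(\|w\|_\infty+\kappa),\qquad\|v-v^\circ\|_\sA\lesssim\Theta^3\kappa(\|w\|_\infty+\kappa).
$$
Finally $u=v+\phi(\cdot,0)+O(\kappa\|v\|_\infty+\Lambda^{-4})$, and $v^\circ+\phi(\cdot,0)=\cR^\tau(\Lambda w+y(\cdot,0))$. Replacing $\cR^\tau$ by $\cR$ costs $O(\Lambda^{-4})$.
\end{proof}

\subsection{Removing the damping}

Let $\cS_N(u_0,f)$ be the solution of $\partial_tu+Lu=N(u)+f$ with $u(0)=u_0$.

\begin{proposition}\label{prop:chain}
Let $R\ge0$, and let $N_0,N_1,\dots$ be a finite or infinite sequence of nonlinearities. Assume that $N_j$ and $N_{j+1}$ are $\Lambda_j$-close, with $\Lambda_j\ge\Lambda_0(R+4)$ and $\sum_j\Lambda_j^{-1}\le1/20$. Let $0<T\le1$ satisfy $T\|N_0\|_{\sC^1}\le1/2$.

Then, on the ball $\|u_0\|_\infty\le R$, the maps $u_0\mapsto\cS_{N_j}(u_0,0)\in L^\infty([0,T]\times M)$ are bounded by $R+3$ and $3$-Lipschitz. Moreover
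$$
\big\|\cS_{N_{j+1}}(u_0,0)-\cS_{N_j}(u_0,0)\big\|_{L^\infty([0,T]\times M)}\le4\Lambda_j^{-1}.
$$
\end{proposition}

\begin{proof}
All functions are restricted to $[0,T]$. Proposition \ref{prop:damped} applies to them, because $\cD_N(u_0,w)$ on $[0,T]$ depends only on $w$ on $[0,T]$. Set $\sigma_j:=\sum_{i<j}\Lambda_i^{-1}$. We prove by induction that, on
$$
\mathcal U_j:=\big\{\|u_0\|_\infty\le R,\ \|f\|_\infty\le1-\sigma_j\big\},
$$
the map $\cS_{N_j}$ is bounded by $R+2+4\sigma_j$ and has Lipschitz constant at most $\mathsf l_j:=2+20\sigma_j$. For $j=0$ this follows from the mild formulation and the choice of $T$.

Assume it for $j$. Write $\Lambda=\Lambda_j$, and let $(u_0,f)\in\mathcal U_{j+1}$. For $\|u\|_\infty\le R+3$, set
$$
w:=u+f/\Lambda,\qquad E:=(\cD_{N_j}-\cD_{N_{j+1}})(u_0,w),\qquad\Psi(u):=\cS_{N_j}(u_0,f-\Lambda E)-E .
$$
By Proposition \ref{prop:damped}, the pair $(u_0,f-\Lambda E)$ lies in $\mathcal U_j$, and
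$$
\|\Psi(u)-\cS_{N_j}(u_0,f)\|_\infty\le4/\Lambda .
$$
So $\Psi$ preserves the ball of radius $R+3$. It is $4/\Lambda$-Lipschitz in $u$, and $(\mathsf l_j+4/\Lambda)$-Lipschitz in $(u_0,f)$. Hence it has a fixed point $u$, whose Lipschitz constant in $(u_0,f)$ is at most
$$
\frac{\mathsf l_j+4/\Lambda}{1-4/\Lambda}\le\mathsf l_j+\frac{20}\Lambda=\mathsf l_{j+1}.
$$

It remains to identify $u$. The function $\tilde u:=u+E$ solves the equation for $N_j$ with forcing $f-\Lambda E=\Lambda(w-\tilde u)$. Thus $\tilde u=\cD_{N_j}(u_0,w)$, and so $u=\cD_{N_{j+1}}(u_0,w)$. Since $\Lambda(w-u)=f$, this means that $u=\cS_{N_{j+1}}(u_0,f)$.
\end{proof}

\section{The generalized parabolic Anderson model}\label{sec:pam}

\subsection{The counterterms}

Fix $\eps\in(0,1]$ and $\lambda\ge1$. We construct deterministic functions $\cC_n(x,a)$, independent of $\lambda$, and use the formal series
$$
\mathbf N(x,a):=\theta F(a)\xi^\eps(x)-\sum_{n\ge2}\theta^n\cC_n(x,a).
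$$
Define $Z=\sum_{n\ge1}\theta^nZ_n$, $Y=\sum_{n\ge1}\theta^nY_n$ and $V$, as functions of $(x,a)$, by
\begin{equation}\label{eq:Z}
Z=G_\lambda Y,\qquad Y=\mathbf N(\cdot,a+Z),\qquad V=(\partial_a\mathbf N)(\cdot,a+Z),
\end{equation}
where compositions are expanded by Taylor's formula at $a$. The coefficients of order $n$ involve only $\cC_2,\dots,\cC_n$. Let $H^{-1}$, $W_n$ and $\psi$ be given by \eqref{eq:H}, and set
$$
m_n^\lambda:=\sum_{i=1}^{n-1}\E\big[W_iZ_{n-i}\big].
$$
This function involves only the $\cC_i$ with $i<n$. We can therefore define recursively
\begin{equation}\label{eq:counter}
\cC_2:=\int_1^\infty(L+s)m_2^s\,ds,\qquad\cC_n:=\int_1^\infty s\,m_n^s\,ds\quad(3\le n\le1/\delta),\qquad\cC_n:=0\quad(n>1/\delta).
\end{equation}
The next lemma shows that the integrals converge.

\begin{lemma}\label{lem:crude}
Each of $Z_n,Y_n,m_n^\lambda,\cC_n$ has the form $\sum_{\bk\in\mathcal K_n}g_\bk(x)F_\bk(a)$, with coefficients $g_\bk$ that do not depend on $F$. The coefficients of $Z_n$ and $Y_n$ are polynomials in $\xi^\eps$, of degree at most $n$ and of the parity of $n$. There are exponents $B_n$ such that the coefficients of
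$$
Y_n,\qquad\lambda Z_n,\qquad V_n,\qquad\lambda^3m_n^\lambda,\qquad\lambda^2(L+\lambda)m_n^\lambda,\qquad\cC_n
$$
are $O(\eps^{-B_n})$ in $L^p(\Omega;L^2\cap L^\infty)$, for every finite $p$, uniformly in $\lambda\ge1$.
\end{lemma}

\begin{proof}
By \eqref{eq:moll}, $\E\|K_\eps\xi\|_2^2\lesssim\eps^{-\nu/2}\|\omega\|_1$ and $\|K_\eps\|_{2\to\infty}\lesssim\eps^{-\nu/4}$. Since Gaussian moments are equivalent, $\xi^\eps$ is $O(\eps^{-\nu/2})$ in $L^p(\Omega;L^2\cap L^\infty)$.

We then argue by induction on $n$. The space $L^2\cap L^\infty$ is an algebra on which $\lambda G_\lambda$ is a contraction. For $i\ge1$, every term of $W_i$ starts with $G_\lambda$ and contains at least two factors $G_\lambda$. This gives the bounds on $m_n^\lambda$, then on $\cC_n$, then on $Y_n,Z_n,V_n$.

For the algebraic form, note that every term of $V_i$, and hence of $W_i$, contains $i$ factors $F$ carrying $i$ derivatives in total. Finally, $m_n^\lambda$ and $\cC_n$ vanish for odd $n$, being built from expectations of odd polynomials. This propagates the parity.
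\end{proof}

We define the functions $c^\eps_\bk$ as the coefficients of the $\cC_n$. The nonlinearity $N^\eps$ in \eqref{eq:ren} is then the value of $\mathbf N$ at $\theta=1$. Since $V_1=F'\xi^\eps$ and $Z_1=FG_\lambda\xi^\eps$, we have
\begin{equation}\label{eq:m2}
(L+s)m_2^s=F'F\;\E\big[\xi^\eps G_s^2\xi^\eps\big].
\end{equation}
As $\int_1^\infty G_s^2\,ds=G_1$, this gives the announced formula for $c^\eps_{(0,1)}$.

We now differentiate \eqref{eq:Z} with respect to $a$, to $\lambda$, and to $\mathbb W$ in a direction $h\in L^2(\mu)$. This gives
\begin{equation}\label{eq:three}
1+\partial_aZ=\psi,\qquad\partial_\lambda Z=-H^{-1}Z,\qquad D_hZ=\theta H^{-1}\big(F(a+Z)\,K_\eps^2(\sqrt\omega\,h)\big).
\end{equation}
Hence
$$
\partial_\lambda Y=-VH^{-1}Z=-(L+\lambda)(H^{-1}-G_\lambda)Z,
$$
so that $\partial_\lambda\E Y_n=-(L+\lambda)m_n^\lambda$. For $n\ge2$, Lemma \ref{lem:crude} shows that $\E Y_n\to-\cC_n$ as $\lambda\to\infty$. Integrating from infinity and using \eqref{eq:counter}, we obtain $\E Z_1=0$ and
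\begin{equation}\label{eq:mean}
\E Z_n=
\begin{cases}
\displaystyle-\int_1^\lambda G_\lambda(L+s)m_2^s\,ds,&n=2,\\[3mm]
\displaystyle\int_\lambda^\infty G_\lambda L\,m_n^s\,ds-\int_1^\lambda s\,G_\lambda m_n^s\,ds,&3\le n\le1/\delta,\\[3mm]
\displaystyle\int_\lambda^\infty G_\lambda(L+s)m_n^s\,ds,&n>1/\delta .
\end{cases}
\end{equation}
We shall use the bounds
\begin{equation}\label{eq:GL}
\|G_\lambda L\|_{\infty\to\infty}\le2,\qquad\|G_\lambda(L+s)\|_{\infty\to\infty}\le\max(2,s/\lambda),
\end{equation}
which follow from $G_\lambda(L+s)=I+(s-\lambda)G_\lambda$.

\subsection{Stochastic estimates}

For a non-negative random variable $U$ and a deterministic quantity $\sigma$, write $U\prec\sigma$ if, for all $p<\infty$ and $\eta>0$,
$$
\|U\|_{L^p(\Omega)}\le C_{p,\eta}\,(\lambda/\eps)^\eta\,\sigma ,
$$
uniformly in $\lambda\ge1$ and $\eps\in(0,1]$. This relation is stable under sums and products. From now on, a bar marks the objects built from $\bar K_{\bar\eps}$, where $\bar K$ is a second regularization, possibly equal to $K$, and $\eps/2\le\bar\eps\le\eps$.

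\begin{theorem}\label{thm:stoch}
For every $n\ge1$ there is $\gamma_n>0$, depending only on $n$ and $\nu$, such that for all $m$ and all $F\in C_b^\infty$,
$$
\|Z_n\|_{\sC^m}\prec\lambda^{-n\delta},\qquad\|Z_n-\bar Z_n\|_{\sC^m}\prec\eps^{\gamma_n}.
$$
\end{theorem}

\begin{proof}
We argue by induction, and assume the result for all orders less than $n$.

\step{Step 1 -- reduction to a second moment.} The $F_\bk(0)$, $\bk\in\mathcal K_n$, are linearly independent polynomials in the derivatives of $F$ at $0$. So each coefficient of $Z_n$ is a fixed linear combination of the functions $Z_n(\cdot,0)$ obtained from finitely many choices of $F$. It is therefore enough to bound $\|f\|_\infty$, where $f$ is $Z_n(\cdot,0)$ or $(Z_n-\bar Z_n)(\cdot,0)$. We set $a=0$ in the rest of the proof.

Suppose that $\|\E f^2\|_\infty\prec\sigma^2$, where $\sigma$ is a product of fixed powers of $\lambda$ and $\eps$. As $f(x)$ is a polynomial of degree at most $n$ in a Gaussian process, hypercontractivity gives $\E|f(x)|^p\lesssim(\E f(x)^2)^{p/2}$. Hence
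$$
\E\|f\|_p^p\lesssim\|\E f^2\|_\infty^{p/2-1}\,\E\|f\|_2^2 .
$$
By Lemma \ref{lem:crude}, the right hand side is $O(\sigma^p(\lambda/\eps)^C)$, with $C$ independent of $p$. On the other hand, for $t\le1$,
$$
\|f\|_\infty\le\|P_tf\|_\infty+t\|Lf\|_\infty\lesssim t^{-\nu/(2p)}\|f\|_p+t\|Lf\|_\infty ,
$$
and $\|Lf\|_\infty\prec\eps^{-B_n}$. Take for $t$ a large fixed power of $\eps/\lambda$, and then take $p$ large. We obtain $\|f\|_\infty\prec\sigma$.

It remains to bound the variance and the mean of $f(x)$, uniformly in $x$.

\step{Step 2 -- the variance.} Write $F(Z)=\sum_j\theta^jf_j$, and set
$$
\cM:=\sum_{i+j=n-1}W_if_j ,
$$
where $f_j$ acts by multiplication. By \eqref{eq:three}, $D_hZ_n=\cM K_\eps^2(\sqrt\omega\,h)$. The Gaussian Poincar\'e inequality $\operatorname{Var}U\le\E\sup_{\|h\|_2\le1}|D_hU|^2$ gives
\begin{equation}\label{eq:poincare}
\begin{aligned}
\operatorname{Var}Z_n(x)&\le\|\omega\|_\infty\,\E\big\|\cM K_\eps^2\big\|_{2\to\infty}^2,\\
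\operatorname{Var}(Z_n-\bar Z_n)(x)&\le\|\omega\|_\infty\,\E\big\|\cM K_\eps^2-\bar\cM\bar K_{\bar\eps}^2\big\|_{2\to\infty}^2 .
\end{aligned}
\end{equation}
For $i,j<n$, the induction hypothesis and \eqref{eq:three} give $\|\psi_i\|_\infty\prec\lambda^{-i\delta}$ and $\|f_j\|_\infty\prec\lambda^{-j\delta}$.

We apply Proposition \ref{prop:ground} with $\tau$ a large fixed power of $\eps/\lambda$. The factor $\tau^{-\eta}$ is absorbed by $\prec$. By Lemma \ref{lem:crude}, the error in part (ii) is smaller than any prescribed power of $\eps/\lambda$. We have $[k]\le2\lambda^{-1}\|k\|_\infty$. By \eqref{eq:kato}, Lemma \ref{lem:approx} and \eqref{eq:G}, we also have
$$
\big[K_\eps^2h\big]\lesssim\big(\lambda^{-\delta}+\tau^c\eps^{-\nu/4}\big)\|h\|_2\lesssim\lambda^{-\delta}\|h\|_2 .
$$
Therefore
\begin{equation}\label{eq:W}
\|W_i\|_{\infty\to\infty}\prec\lambda^{-1-i\delta}\quad(i<n),\qquad\big\|\cM K_\eps^2\big\|_{2\to\infty}\prec\lambda^{-n\delta}.
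\end{equation}
The second bound is the required estimate on the variance of $Z_n$.

\step{Step 3 -- the mean.} By \eqref{eq:W} and the induction hypothesis,
\begin{equation}\label{eq:m}
\|m_n^s\|_\infty\lesssim(s/\eps)^\eta s^{-1-n\delta}\qquad(s\ge1,\ \eta>0).
\end{equation}
We insert this bound in \eqref{eq:mean} and use \eqref{eq:GL}. For $n>1/\delta$ we get
$$
\|\E Z_n\|_\infty\lesssim\lambda^{-1}\int_\lambda^\infty(s/\eps)^\eta s^{-n\delta}ds\prec\lambda^{-n\delta}.
$$
For $3\le n\le1/\delta$ we get
$$
\|\E Z_n\|_\infty\lesssim\int_\lambda^\infty(s/\eps)^\eta s^{-1-n\delta}ds+\lambda^{-1}\int_1^\lambda(s/\eps)^\eta s^{-n\delta}ds\prec\lambda^{-n\delta}.
$$
For $n=2$ we use \eqref{eq:m2}. Since $K_\eps^2$ is a symmetric Markov operator,
$$
\E\big[\xi^\eps G_s^2\xi^\eps\big](x)=\int K_\eps^2(x,y)\,\omega(y)\,(G_s^2K_\eps^2)(x,y)\,\mu(dy)
$$
is bounded by $\|\omega\|_\infty\|G_s\|_{2\to\infty}^2\lesssim s^{-2\delta}$. As $2\delta\le1$, we get $\|\E Z_2\|_\infty\prec\lambda^{-2\delta}$. This proves the first estimate of the theorem at order $n$.

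\step{Step 4 -- the variance of the difference.} Let $\gamma:=\min(1,\gamma_1,\dots,\gamma_{n-1})$. Let $\eps_1\in[\eps,1]$, and mark with $\flat$ the objects built from $K_{\eps_1}$. Summing the induction hypothesis over dyadic scales gives
$$
\|Z_i-Z_i^\flat\|_{\sC^1}+\|\bar Z_i-Z_i^\flat\|_{\sC^1}\prec\eps_1^\gamma\qquad(i<n).
$$
We split
$$
\cM K_\eps^2-\bar\cM\bar K^2_{\bar\eps}=(\cM-\cM^\flat)K_\eps^2-(\bar\cM-\cM^\flat)\bar K_{\bar\eps}^2+\cM^\flat\big(K_\eps^2-\bar K_{\bar\eps}^2\big).
$$
The operators $\mathcal W_i$ of Proposition \ref{prop:ground} are polynomials in the $\psi_j$, and the $f_j$ are polynomials in the $Z_i$. So the argument of Step 2, with one value of $\tau$ for all three regularizations, bounds the $L^2\to L^\infty$ norms of the first two terms by $\prec\eps_1^\gamma$.

For the third term, $\cM^\flat$ is a finite sum of operators $\mathcal A\,G_\lambda f_j^\flat$. By Lemma \ref{lem:crude}, $\|\mathcal A\|_{\infty\to\infty}\prec\eps_1^{-C}$ and $\|f_j^\flat\|_\infty\prec\eps_1^{-C}$, with $C=C(n,\nu)$. We split $G_\lambda=\int_0^\infty e^{-\lambda t}P_t\,dt$ at the time $t_0=\eps^{1/8}$. The part $t\le t_0$ has norm $O(t_0^\delta)$ from $L^2$ to $L^\infty$. The other part has the kernel $g_x:=\int_{t_0}^\infty e^{-\lambda t}p_t(x,\cdot)\,dt$. By \eqref{U} and the spectral theorem,
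$$
\|g_x\|_\infty+\|L^{1/2}g_x\|_2\lesssim t_0^{-2}.
$$
Every Dirichlet form satisfies
$$
\|L^{1/2}(fg)\|_2\le\|f\|_\infty\|L^{1/2}g\|_2+\|g\|_\infty\|L^{1/2}f\|_2
$$
for bounded $f,g$ in its domain \cite[Theorem 1.4.2]{FOT}. Moreover $\|L^{1/2}Z_i^\flat\|_2^2\le\langle Y_i^\flat,Z_i^\flat\rangle$. After enlarging $C$, we get $\sup_x\|L^{1/2}(f_j^\flat g_x)\|_2\prec\eps_1^{-C}t_0^{-2}$. By \eqref{eq:moll},
$$
\sup_x\big\|(K_\eps^2-\bar K^2_{\bar\eps})(f_j^\flat g_x)\big\|_2\prec\eps_1^{-C}\eps^{1/4}.
$$
By duality, the third term has norm $\prec\eps_1^{-2C}\eps^{\delta/8}$. We take for $\eps_1$ a small positive power of $\eps$. Then \eqref{eq:poincare} bounds the variance of $Z_n-\bar Z_n$ by a positive power of $\eps$.

\step{Step 5 -- the mean of the difference.} Proposition \ref{prop:ground} and the induction hypothesis also give $\|W_i-\bar W_i\|_{\infty\to\infty}\prec\eps^\gamma$ for $i<n$. Hence $\|m_n^s-\bar m_n^s\|_\infty\lesssim(s/\eps)^\eta\eps^\gamma$. Interpolating with \eqref{eq:m}, we get for $0<\iota<1$
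$$
\|m_n^s-\bar m_n^s\|_\infty\lesssim(s/\eps)^\eta\,\eps^{\iota\gamma}\,s^{-(1-\iota)(1+n\delta)}.
$$
Choose $\iota$ so small that $(1-\iota)(1+n\delta)$ exceeds $1$, and exceeds $2$ if $n\delta>1$. In each of the three cases of \eqref{eq:mean}, the bounds \eqref{eq:GL} then give $\|\E Z_n-\E\bar Z_n\|_\infty\prec\eps^{\iota\gamma}$. With Steps 1 and 4, this proves the second estimate.
\end{proof}

Truncating the series at a high order produces correctors. The case $n=1$, $\lambda=1$, $F\equiv1$ of the theorem also shows that $G_1\xi^\eps$ converges in $L^\infty$ to $G_1\xi$, with $\|G_1\xi^\eps-G_1\xi\|_\infty\prec\eps^{\gamma_1}$.

\begin{proposition}\label{prop:close}
There are $\varsigma>0$ and $B\ge1$ such that, with $\Lambda=\eps^{-\varsigma}$, the following holds outside an event of probability $O(\eps^p)$ for every $p$. The nonlinearities $N^\eps$ and $\bar N^{\bar\eps}$ are $\Lambda$-close, and the corrector $\phi$ of $N^\eps$ satisfies
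\begin{equation}\label{eq:first}
\big\|\phi-F(a)G_\Lambda\xi^\eps\big\|_\infty+\big\|G_1\xi^\eps-G_1\xi\big\|_\infty\le\Lambda^{-3\delta/2}.
\end{equation}
\end{proposition}

\begin{proof}
Set $\varsigma:=\frac14\min_{n\le4/\delta}\gamma_n$, and take $\lambda=\Lambda$. The loss allowed in $\prec$ is now an arbitrarily small power of $\Lambda$. For every $n$ and $m$ we have
$$
\|Z_n-\bar Z_n\|_{\sC^m}\prec\Lambda^{-4}.
$$
This follows from the second estimate of Theorem \ref{thm:stoch} when $n\le4/\delta$, and from the first one otherwise.

By Lemma \ref{lem:crude} we can choose $B$ such that $\|\xi^\eps\|_\infty+\sum_n\|\cC_n\|_{\sC^m}\prec\Lambda^{B-1}$ for all $m$. We then choose $n_*$ with $n_*\delta\ge B+5$, and set
$$
\phi:=\sum_{n\le n_*}Z_n,\qquad y:=\sum_{n\le n_*}Y_n .
$$
Thus $\phi=G_\Lambda y$, with $\|\phi\|_{\sC^4}\prec\Lambda^{-\delta}$ and $\|\phi-Z_1\|_\infty\prec\Lambda^{-2\delta}$. Consider the function of a real variable
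$$
\theta\longmapsto\mathbf N\Big(\cdot,\ a+\sum_{n\le n_*}\theta^nZ_n\Big).
$$
Its value at $\theta=1$ is $N^\eps(\cdot,a+\phi)$. Its Taylor polynomial of order $n_*$ at $0$ takes the value $y$ at $\theta=1$. In its derivative of order $n_*+1$, at most $1/\delta$ derivatives fall on the explicit powers of $\theta$ in $\mathbf N$. Each of the others gains a factor $\Lambda^{-\delta}$, since for $0\le\theta\le1$
$$
\Big\|\partial_\theta^j\sum_{n\le n_*}\theta^nZ_n\Big\|_{\sC^4}\prec\Lambda^{-j\delta}.
$$
Taylor's formula gives
$$
\|y-N^\eps(\cdot,a+\phi)\|_{\sC^4}\prec\Lambda^{B}\Lambda^{1-n_*\delta}\le\Lambda^{-4}.
$$
The same estimates hold for $\bar N^{\bar\eps}$. Each bound beats the one required in Definition \ref{def:corrector} or in \eqref{eq:first} by a power of $\Lambda$, so Markov's inequality concludes.
\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
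Set $\eps_j=2^{-j}$ and $\Lambda_j=\eps_j^{-\varsigma}$. Let $N_j$ be the nonlinearity built from $e^{-\eps_jL}\xi$, and let $S^{(j)}_t$ be its flow. By Proposition \ref{prop:close} and the Borel--Cantelli lemma, almost surely, for all large $j$, the nonlinearities $N_j$ and $N_{j+1}$ are $\Lambda_j$-close and \eqref{eq:first} holds. We work on this event.

For $\eps_{j+1}<\eps\le\eps_j$ and an arbitrary regularization, let $\Omega_\eps$ be the event that $N_j$ and $N^\eps$ are $\Lambda_j$-close. Its complement has probability $O(\eps^p)$ for all $p$. On $\Omega_\eps$ we may end a chain $N_{j_0},\dots,N_j$ with $N^\eps$ in Proposition \ref{prop:chain}. So the bounds below for $S^{(j+1)}$ also hold for $S^\eps$ on $\Omega_\eps$.

\step{Step 1 -- an a priori bound.} Choose $j_*$ so large that the sequence $(N_j)_{j\ge j_*}$ satisfies the assumptions of Proposition \ref{prop:chain} with $R=0$. So do its translates $N_j(\cdot,a+\cdot)$, with the same time $T_*>0$. Hence, for $j\ge j_*$, $a\in\R$ and $t\le T_*$,
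\begin{equation}\label{eq:const}
\big\|S^{(j)}_ta-a\big\|_\infty\le3,\qquad\big\|S^{(j+1)}_ta-S_t^{(j)}a\big\|_\infty\le4\Lambda_j^{-1}.
\end{equation}
We compare with the constant data $\pm\|u_0\|_\infty$ and iterate in time. This gives, for all $t\ge0$ and $j\ge j_*$,
\begin{equation}\label{eq:apriori}
\big\|S_t^{(j)}u_0\big\|_\infty\le\|u_0\|_\infty+3(1+t/T_*).
\end{equation}

\step{Step 2 -- convergence.} Fix $T$ and $R$, and set $R':=R+3(1+T/T_*)$. We apply Proposition \ref{prop:chain} with radius $R'$, starting from a large enough index $j'\ge j_*$. It gives a time $T'>0$ such that, for $j\ge j'$ and $t\le T'$, the map $S_t^{(j)}$ is $3$-Lipschitz on the ball of radius $R'$, and is within $4/\Lambda_j$ of $S_t^{(j+1)}$ there.

By \eqref{eq:apriori}, trajectories started in the ball of radius $R$ stay in the ball of radius $R'$ up to time $T$. Set $n=\lceil T/T'\rceil$. By iteration, for $t\le T$, the map $S_t^{(j)}$ is $3^n$-Lipschitz on the ball of radius $R$, and
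$$
\sup_{\|u_0\|_\infty\le R}\big\|S^{(j+1)}_tu_0-S^{(j)}_tu_0\big\|_\infty\le4\cdot3^n\Lambda_j^{-1}.
$$
These bounds are summable, so $S^{(j)}_t$ converges to a map $S_t$. The semiflow property, the monotonicity, the Lipschitz bound and \eqref{eq:apriori} pass to the limit. This proves (b). The same bound for $S^\eps-S^{(j)}$ on $\Omega_\eps$ proves (a), with one limit for all regularizations.

\step{Step 3 -- small times.} It is enough to prove (c) for small $t$, since $\sup_{t\le1}\|X_t\|_\infty<\infty$ and, by \eqref{eq:const} and monotonicity, $\|S_ta-a\|_\infty\le3(1+t/T_*)$. Let $\Lambda_{j+1}^{-1}<t\le\Lambda_j^{-1}$ with $j$ large, and write $\Lambda=\Lambda_j$. All the bounds below are invariant under translation, so we take $a=0$.

Let $\phi=G_\Lambda y$ be the corrector of $N_j$. On the time interval $[0,1/\Lambda]$, set $u(s):=S_s^{(j)}0$ and
$$
U(s):=\int_0^sP_r\,y(\cdot,0)\,dr=\Big(I-P_s+\Lambda\int_0^sP_r\,dr\Big)\phi(\cdot,0).
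$$
We have $u=\cD_{N_j}(0,u)$ and $\|u\|_\infty\le3$. We also have $U=\cR(\Lambda U+y(\cdot,0))$ and $\|U\|_\infty\le3\kappa$. On this interval $\Lambda\cR$ has norm at most $1-e^{-1}$, so Proposition \ref{prop:damped}(ii) gives
$$
\|u-U\|_\infty\le(1-e^{-1})\|u-U\|_\infty+O\big(\Theta^3\kappa\,(\|u-U\|_\infty+\kappa)\big).
$$
Hence $\|u-U\|_\infty\lesssim\Theta^3\kappa^2\le\Lambda^{-3\delta/2}$.

The identity
$$
\int_0^tP_r\,dr=\Big(I-P_t+\lambda\int_0^tP_r\,dr\Big)G_\lambda,
$$
used with $\lambda=\Lambda$ and $\lambda=1$, together with \eqref{eq:first}, gives $\|U(t)-F(0)X_t\|_\infty\lesssim\Lambda^{-3\delta/2}$. Finally $\|S_t0-u(t)\|_\infty\lesssim\Lambda^{-1}$ by \eqref{eq:const}. Since $3\delta/2<1$ and $t\simeq1/\Lambda$, part (c) follows.
\end{proof}

\begin{remark}\label{rem:linear}
Part (a) also holds for $F(u)=u$. Choose $F_1\in C_b^\infty$ equal to the identity on $[-1,1]$. On that interval only the indices $\bk=(0,1,\dots,1)$ contribute to \eqref{eq:ren}, and the equation for $F_1$ coincides with the linear one. The function $0$ is a solution. By the uniform Lipschitz bound of Step 2, solutions with small enough data stay in $[-1,1]$ up to time $T$. So (a) holds for the linear equation with small data, and then for all data by linearity.
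\end{remark}

\appendix

\section{Heat kernel estimates}

We use the representation $Q_t=\E P_{\tau\Pi}$, where $\Pi$ is a Poisson variable of mean $t/\tau$.

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Let $t_0=\tau^{1/12}$. By \eqref{U} and the spectral theorem, $|p_{t_0+h}-p_{t_0}|\lesssim ht_0^{-3}$ for $0\le h\le1$. With \eqref{eq:tight} and \eqref{T}, this gives
$$
\int|p_{t_0+h}-p_{t_0}|(x,y)\,\mu(dy)\lesssim(ht_0^{-3})^{1-\vartheta_0}\int(p_{t_0+h}+p_{t_0})^{\vartheta_0}(x,y)\,\mu(dy)\lesssim(ht_0^{-3})^{1-\vartheta_0}.
$$
The resulting bound is trivial for $h\ge1$. Since the $P_t$ are contractions, we obtain
$$
\|P_t-P_{t'}\|_{\infty\to\infty}\lesssim\big(|t-t'|\,t_0^{-3}\big)^{1-\vartheta_0}\qquad(t,t'\ge t_0).
$$
The variable $\tau\Pi$ has mean $t$ and variance $\tau t$. For $t\ge2t_0$, Chebyshev's inequality gives $\mathbb P(\tau\Pi<t_0)\le2\tau/t_0$. Hence
$$
\|P_t-Q_t\|_{\infty\to\infty}\lesssim\big(t^{1/2}\tau^{1/4}\big)^{1-\vartheta_0}+\tau/t_0 .
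$$
For $t\le2t_0$ we use the bound $2$. The lemma follows with $c=\min\{1/12,(1-\vartheta_0)/4\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weights}]
Set $g:=s^{-1}\int_s^{2s}g_r\,dr$. For $r\le2$, condition \eqref{T} gives $\langle g_r,\rho_x\rangle\le c_0\,\E e^{c_0\tau(1+\Pi)}\lesssim1$. By \eqref{eq:tight},
\begin{equation}\label{eq:gtight}
\int g^{\vartheta'}d\mu\lesssim1\qquad(\vartheta_0\le\vartheta'\le1).
\end{equation}
By \eqref{U} and the spectral theorem, for every $m\ge0$,
$$
|\partial_r^mg_r(y)|=\big|\big\langle p_{\tau/2}(y,\cdot),\ell^mQ_r\,p_{\tau/2}(x,\cdot)\big\rangle\big|\le C_m\tau^{-2}r^{-m}.
$$
The Gagliardo--Nirenberg inequality on $[1,2]$ states that
$$
\|\varphi\|_{C^1}\le C_m\|\varphi\|_{L^1}^\vartheta\|\varphi\|_{C^m}^{1-\vartheta},\qquad\vartheta=1-\frac2{m+1}.
$$
We apply it to $\varphi(\sigma)=g_{s\sigma}(y)$, with $m$ so large that $2\vartheta-1\ge\vartheta_0$ and $4(1-\vartheta)\le\eta$. We obtain, for $s\le r\le2s$,
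$$
g_r+s|\partial_rg_r|\le\mathsf k\,g^\vartheta=:\chi^2,\qquad\mathsf k:=C\tau^{-2(1-\vartheta)}.
$$

Let $h$ be either $g$ or $g+g_r$. Since $\ell g_r=-\partial_rg_r$, we have
$$
g\le h\le2\chi^2,\qquad h\lesssim\tau^{-2},\qquad s|\ell h|\le2\chi^2 .
$$
For $a,b>0$, the Cauchy--Schwarz inequality gives
$$
(a^{\vartheta/2}-b^{\vartheta/2})^2\le C_\vartheta\,(a-b)(b^{\vartheta-1}-a^{\vartheta-1}).
$$
So, for every $\sigma>0$, by \eqref{eq:gtight},
$$
s\,\cE\big((h+\sigma)^{\vartheta/2}\big)\lesssim s\,\big\langle-\ell h,(h+\sigma)^{\vartheta-1}\big\rangle\lesssim\mathsf k\int g^{2\vartheta-1}d\mu\lesssim\mathsf k .
$$
Fatou's lemma gives $s\,\cE(h^{\vartheta/2})\lesssim\mathsf k$. In particular $\|\chi\|_2^2+s\,\cE(\chi)\lesssim\mathsf k^2$.

Finally $h^{1-\vartheta/2}=h^{1/2}h^{(1-\vartheta)/2}\lesssim\mathsf k^{1/2}\chi$, so the mean value theorem gives
$$
|\nabla h|\lesssim\mathsf k^{1/2}\big(\overline{\chi^2}\big)^{1/2}\big|\nabla h^{\vartheta/2}\big| .
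$$
Since $\nabla g_r=\nabla(g+g_r)-\nabla g$, we can take
$$
\zeta_r:=C\,\mathsf k^{1/2}\Big(\big|\nabla(g+g_r)^{\vartheta/2}\big|+\big|\nabla g^{\vartheta/2}\big|\Big).
$$
Then $s\iint\zeta_r^2J\lesssim\mathsf k^2\lesssim\tau^{-\eta}$.
\end{proof}

\end{document}
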